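\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\PP}{{\bf P}}
\newcommand{\q}{{\bf q}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cD}{{\cal D}}
\newcommand{\sL}{{\sf L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cdet}{cdet}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{predl}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{theor}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]

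\title{Quantum Hitchin systems for the real forms $U(p,q)$ and their spectrum in the Schottky parameterization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the joint spectrum of the quantum $GL(N)$ Hitchin Hamiltonians on a real Schottky curve of any genus. An arbitrary real form $U(p,q)$ is placed on each oval, subject only to one of the forms being compact. The spectrum is discrete. It consists exactly of the opers whose transition matrix $A$ across an oval of type $U(p,q)$ satisfies $(A-1)^2=0$ and $\rk(A-1)\le\min(p,q)$. This is an analytic Langlands correspondence over the real numbers for these forms, in all ranks and genera. It implies a transfer of spectra between the real forms, of Jacquet--Langlands type.
\end{abstract}

\section{Introduction}

Levin and Olshanetsky \cite{LO} wrote the Hitchin systems \cite{H} in the Schottky parameterization. One of their motivations was that the quantum quadratic Hamiltonians are the critical level operators of the Knizhnik--Zamolodchikov--Bernard equations \cite{B}. All the Hamiltonians were quantized by Beilinson and Drinfeld \cite{BD}, and their joint eigenvalues are opers. To solve the quantum system one has to say which opers occur in a Hilbert space.

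This is the subject of the analytic Langlands correspondence \cite{Te,EFK1,EFK2}. Over $\R$ the Hilbert space depends on a real form of the group chosen on each oval of the curve. Gaiotto and Witten \cite{GW} and Etingof, Frenkel and Kazhdan \cite{EFK3} predicted that the spectrum is cut out by topological conditions on the ovals. In \cite{EFK3} these conditions are worked out for $GL(1)$ and proposed for $SL(2)$. In genus zero the compact form gives the Gaudin model, whose spectrum is known \cite{MTV,R}. For related results in genus zero and one see \cite{AT,TV}.

Here we find and prove these conditions for all the forms $U(p,q)$ of $GL(N)$, in any genus (Theorem 5.1). We assume that one oval carries the compact form. This makes the space of real bundles compact, as happens for automorphic forms on a unitary group that is definite at one place.

The proof has three steps. First, the Hecke operator has one-sided expansions on every oval, and their sum is twice the Cauchy kernel of the quantum spectral curve. This gives $A+A^{-1}=2$. Second, we add movable complex marked points. The solutions of $A+A^{-1}=2$ then form finitely many irreducible families, and the spectrum is a union of whole families. Third, the classical limit tells us which families belong to a given real form.

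Several ideas are borrowed. Hecke operators, their differential equation, and their use for restricting the monodromy come from \cite{EFK2,EFK3}. The use of the Wronski map together with Weyl modules follows the genus zero work of Mukhin, Tarasov and Varchenko \cite{MTV}. The determinant formula for the Hamiltonians is due to Talalaev \cite{T} and Chervov and Molev \cite{CM}.

We do not treat the case where no oval is compact, nor non-dividing curves, nor other groups. We show that the multiplicities are finite but do not compute them.

\section{Moduli of Hermitian vector bundles}

{\bf 1.} Let $\G\subset SL(2,\R)$ be a Schottky group of rank $g\ge1$. We take $\infty$ to be a limit point, so the domain of discontinuity $\Om$ lies in $\C$. The curve $\Si=\Om/\G$ has the involution $z\mapsto\bar z$ and the real square root $\ka={\cal O}(-1)/\G$ of its canonical bundle $K$. Points and subsets of $\Si$ and their preimages in $\Om$ are denoted by the same letters.

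The components of $\Om\cap\R$ will be called {\it gaps}. They cover the ovals $O_0,\dots,O_r$, which bound the image $\Si_+$ of the upper half-plane. Every real curve of positive genus that is divided by its real points arises in this way. Choose a gap $I_i$ over $O_i$, and a generator $c_i$ of its stabilizer. The choice can be made so that $c_1,\dots,c_r$ are part of a free basis of $\G=\pi_1(\Si_+)$.

\bigskip
{\bf 2.} A {\it Hermitian bundle} is a holomorphic bundle $E$ of rank $N$ on $\Si$ with nondegenerate sesquilinear pairings
$$h_z:E_z\times E_{\bar z}\to\C,\qquad h_{\bar z}(v,u)=\overline{h_z(u,v)},$$
which define a holomorphic isomorphism of $E$ with its conjugate dual. Such a bundle has degree zero. On $O_i$ the pairing is a Hermitian form of some signature $(p_i,q_i)$. We always assume that $q_0=0$, and we put
$$\q=(q_1,\dots,q_r),\qquad m_i(\q)=\min(p_i,q_i).$$

Fix a nonempty set $o=\{o_1,\dots,o_n\}\subset O_0$. Semistable bundles of degree zero with frames at $o$ have a smooth quasi-projective fine moduli space $\cN_o$ \cite{S}. Passing to the conjugate dual is an antiholomorphic involution of $\cN_o$. Let $M_{\q,o}$ be the set of Hermitian bundles of signature $\q$ with orthonormal frames at $o$.

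\begin{predl}
$M_{\q,o}$ is a compact connected component of the real locus of $\cN_o$.
\end{predl}
{\it Proof.} Let $F$ be a subbundle of a Hermitian bundle $E$. Then $\deg F^\perp=\deg F$. Since $h$ is definite on $O_0$, the map $F\oplus F^\perp\to E$ is generically bijective. Hence $\deg F\le0$, and $E=F\oplus F^\perp$ if $\deg F=0$. So $E$ is an orthogonal sum of stable bundles of degree zero.

Framed semistable bundles have no automorphisms. Therefore a real point of $\cN_o$ carries a unique $h$ for which the frames are orthonormal. The signature is locally constant on the real locus.

It remains to prove compactness and connectedness; compare \cite{BHH}. By the Narasimhan--Seshadri theorem, $h(u,v)=(u,Tv)$ for a flat metric $(\,,)$ and parallel maps $T:E_{\bar z}\to E_z$. We rescale the metric on each stable summand so that $T$ is unitary. Then $T$ is a unitary involution $T_i$ on $O_i$, and $T_0=1$. Thus $E$ is determined by a representation $\rho:\G\to U(N)$ and unitary involutions $T_i$ of signature $(p_i,q_i)$ commuting with $\rho(c_i)$. Conversely, such data give a Hermitian bundle: glue two copies of the flat bundle $\rho$ on $\Si_+$ by the $T_i$. These data, together with the frames, form a compact connected space. $\Box$

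\bigskip
A covector on $\cN_o$ is an element of $H^0(\Si,\End E\otimes K(o))$. We write the real covectors on $M_{\q,o}$ as $-\sqrt{-1}\,\phi(z)dz$ and call $\phi$ a {\it real Higgs field}. The reality condition says that $\phi(s)$ is self-adjoint with respect to $h_s$ for real $s$.

\bigskip
{\bf 3.} Put $d(E)=\det R\G(\Si,E\otimes\ka)$. The critical line bundle is
$$\cL_E=d(E)^{N}\otimes d(\det E)^{-1}.$$
By Deligne's Riemann--Roch isomorphism \cite{De} and Serre duality, $\cL^2$ is isomorphic to $\det R\G(\End E)$. This is the canonical bundle of the stack of bundles of degree zero, and of $\cN_o$. So for a section $\psi$ of $\cL$ over $M_{\q,o}$ the expression $|\psi^2|$ is a density, and $L^2(M_{\q,o},\cL)$ is defined. On $M_{\q,o}$ the bundle $\cL$ differs from the half-densities used in \cite{EFK3} by a flat bundle with holonomy $\pm1$.

Let $\la=(\la_1,\dots,\la_n)$ be dominant weights of $GL(N)$, and $V_{\la_a}$ the irreducible representations. The Hilbert space of the system with spins $\la$ is
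$${\cal H}(\q,\la)=L^2\Big(M_{\q,o},\ \cL\otimes\bigotimes_aV_{\la_a}(E_{o_a})\Big)^{U(N)^n}.$$
The case $\la=0$ is the system without marked points. These spaces are the multiplicity spaces of $U(N)^n$ in $L^2(M_{\q,o},\cL)$.

We shall also use more general {\it coefficient bundles} $\cW$. By this we mean vector bundles built functorially from the restriction of $E$ to a finite subscheme of $\Si$, whose points form the support of $\cW$. Invariant sections of $\cL\otimes\cW$ over $M_{\q,o}$ do not depend on the choice of $o$.

\section{Quantum Hamiltonians and Hecke modifications}

{\bf 1.} We recall the construction of \cite{BD}. Let $x\in\Om$ lie outside $o$ and the support of $\cW$. Trivialize $E$ on a small disc around $x$. A loop $B(z)$ on the boundary of the disc changes the gluing and gives a bundle $EB$, trivialized on the disc by the columns of $B$.

The action of the loop algebra lifts to an action of the affine algebra on local sections of $\cL\otimes\cW$. Its cocycle corresponds to the form $-N\tr XY+\tr X\tr Y$, which is the critical level. If $B$ is holomorphic and invertible outside the disc and $B(\infty)=1$, the lift is the following. The line $d(EB)\otimes d(E)^{-1}$ depends only on $B$, so we may compute it for the trivial bundle on $\PP^1$. There it is canonically trivial, because ${\cal O}(-1)^N$ and its modification have no cohomology.

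Let $L_{ab}(x)$ be the action of $e_{ab}/(z-x)$. Consider the column determinant
\begin{equation}\label{D}
\cD=\cdet\big(\p_x+L(x)\big)=\p_x^N+S_1(x)\p_x^{N-1}+\dots+S_N(x).
\end{equation}
By \cite[Theorem 3.1]{CM}, its coefficients come from central vectors of the vacuum module at the critical level. Hence the $S_l(x)$ are holomorphic differential operators on $\cL\otimes\cW$ over $\cN_o$, independent of the trivialization. They commute with each other and with changes of frames, and they are holomorphic in $x$. These are the quantum Hitchin Hamiltonians. A joint eigenvalue is a scalar operator
$$\chi=\p_x^N+\chi_1(x)\p_x^{N-1}+\dots+\chi_N(x).$$

The Hamiltonians restrict to real analytic operators on $M_{\q,o}$. The principal symbol of $S_l(x)$ is $e_l(\phi(x))$, the $l$-th elementary symmetric function of the eigenvalues of the Higgs field. Take more than $N(2g-2+n)$ points $s_a\in O_0$, outside $o$ and the support of $\cW$, and put
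\begin{equation}\label{L}
\sL=\sum_a\big(S_1(s_a)^2-2S_2(s_a)\big).
\end{equation}
Its symbol is $\sum_a\tr\phi(s_a)^2$. The matrices $\phi(s_a)$ are Hermitian, and by semistability they cannot all vanish unless $\phi=0$. So $\sL$ is elliptic with a positive scalar symbol. It has compact resolvent, and its eigensections are real analytic.

\begin{lem}\label{exp}
Let $\cW=\cW'\otimes V_\mu(E_w)$, where $w$ is outside the support of $\cW'$. Then every eigenvalue $\chi$ on invariant sections has a regular singularity at $w$, with exponents
\begin{equation}\label{expo}
\mu_N,\ \mu_{N-1}+1,\ \dots,\ \mu_1+N-1.
\end{equation}
\end{lem}
{\it Proof.} We may assume $w\notin o$. Trivialize $E$ on a disc containing $x$ and $w$. The frames of $EB$ and $E$ at $w$ differ by $B(w)$. Hence
$$L_{ab}(x)=\tilde L_{ab}(x)-\frac{e_{ab}}{x-w}.$$
Here $e_{ab}$ acts in $V_\mu$, while $\tilde L_{ab}(x)$ changes the gluing on the boundary of the disc. The latter is holomorphic at $x=w$ and commutes with $\End V_\mu$. So $S_l(x)$ has a pole of order at most $l$, with the same leading coefficient as in $\cdet(\p_x-e/(x-w))$.

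These leading coefficients commute with $GL(N)$. On the highest weight vector only the diagonal term of the last determinant survives. It equals
$$\Big(\p_x-\frac{\mu_1}{x-w}\Big)\cdots\Big(\p_x-\frac{\mu_N}{x-w}\Big),$$
which has the exponents (\ref{expo}). $\Box$

\bigskip
{\bf 2.} Let $x\ne y$ be points of $\Si$, and choose lines $\ell\subset E_y$ and $\ell'\subset E_x^*$. The Hecke modification $E'$ is the sheaf of sections of $E$ which may have a simple pole along $\ell$ at $y$ and are annihilated by $\ell'$ at $x$. We have
$$d(E')=d(E)\otimes\ell\otimes\ell'\otimes(\ka_x\ka_y)^{-1},$$
and a similar formula for $\det E'$. The canonical bundle of $\PP(E_y)$ is $\ell^N\otimes(\det E_y)^{-1}$. Therefore
\begin{equation}\label{can}
\cL_{E'}=\cL_E\otimes K_{\PP(E_y)\times\PP(E_x^*)}\otimes(\ka_x\ka_y)^{1-N}.
\end{equation}
Also $\cW_{E'}=\cW_E$ if $x,y$ are outside the support. Thus for a section $\psi$ of $\cL\otimes\cW$ the values $\psi(E')$ make up a form $\alpha_\psi$ of top degree on the space of modifications of $E$.

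Suppose that $x,y$ lie in a small disc on which $E$ is trivialized. If $\ell$ and $\ell'$ pair nontrivially, let $P$ be the rank one projector with image $\ell$ whose kernel is annihilated by $\ell'$. Then $E'=EB_R$, where
\begin{equation}\label{BR}
B_R(z)=1+\frac{R}{z-y}=1-P+P\,\frac{z-x}{z-y},\qquad R=(y-x)P.
\end{equation}
Up to sign, the trivialization coming from $\PP^1$ selects the vector $R$ in $\ell\otimes\ell'$, and the vector $y-x$ in the corresponding line for $\det E$. So, after fixing a universal constant in (\ref{can}),
\begin{equation}\label{alpha}
\alpha_\psi=\frac{(x-y)^{N-1}}{(N-1)!}\,(B_R\psi)(E)\,dP.
\end{equation}
Here $dP$ is the invariant holomorphic volume form on the variety of rank one projectors. It is normalized to have integral $1$ over the cycle $\Pi$ of orthogonal projectors, which is oriented by the complex structure on the space of lines $\ell$.

Let $\psi$ be holomorphic near $E$. If $x$ is close to $y$, the bundles $EB_R$ with $P\in\Pi$ are close to $E$, and we put
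$$Q(x,y)\psi(E)=\int_\Pi\alpha_\psi .$$

\begin{predl}\label{cauchy}
$Q$ is the Cauchy kernel of $\cD$:
$$\cD_xQ(x,y)=0,\qquad Q(x,y)=\frac{(x-y)^{N-1}}{(N-1)!}+O\big((x-y)^N\big).$$
\end{predl}
{\it Proof.} The second statement is clear from (\ref{alpha}). For the first, put $M=\p_x+L(x)$. Let $h_k=\tr(\Sym_kM_1\cdots M_k)$, where $\Sym_k$ is the symmetrizing projector on $(\C^N)^{\otimes k}$. The matrix $M$ is a Manin matrix \cite{CM}. For such matrices the MacMahon theorem \cite{GLZ}, \cite[Chapter 3]{Mo} states that
\begin{equation}\label{mac}
\cdet(M-u)\sum_{k\ge0}h_ku^{-N-k}=(-1)^N .
\end{equation}

We have $B_R=\exp\big(P\int_x^y\frac{dv}{z-v}\big)$, and the operators $L_P(v)=\sum P_{ab}L_{ab}(v)$ commute with each other. So $B_R$ acts by the Taylor series
$$\sum_k\frac{\epsilon^k}{k!}\,(\p_x+L_P(x))^k\cdot1,\qquad\epsilon=y-x.$$
Now $\p_x+L_P=\sum P_{ab}M_{ab}$, and $\int_\Pi P^{\otimes k}dP=\binom{N+k-1}{k}^{-1}\Sym_k$. Hence
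$$Q(x,x+\epsilon)=(-1)^{N-1}\sum_k\frac{\epsilon^{N-1+k}}{(N-1+k)!}\,h_k\cdot1 .$$
Apply (\ref{mac}) to $1$, replace $u^{-m-1}$ by $\epsilon^m/m!$, and drop the nonnegative powers of $u$. Multiplication by $u$ becomes $\p_\epsilon$. Since $\p_x-\p_\epsilon$ is the derivative in $x$ at fixed $y$, we obtain $\cD_xQ=0$. $\Box$

\bigskip
On an eigensection, $Q$ acts by the Cauchy kernel of the eigenvalue,
\begin{equation}\label{ff}
Q_\chi(x,y)=f^*(y)f(x).
\end{equation}
Here $f$ is a column of $N$ independent solutions of $\chi f=0$, and $f^*$ is a row of $N$ independent functions determined by $f$. If $f$ is replaced by $Af$, then $f^*$ is replaced by $f^*A^{-1}$.

The isomorphism (\ref{can}) does not involve the coordinate. Therefore the solutions of $\chi$ form a local system of sections of $\ka^{1-N}$ on the complement of a finite subset of $\Si$. A monic operator of order $N$ with this property is called an {\it oper}.

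\section{Hecke operators near the ovals}

{\bf 1.} Let $E\in M_{\q,o}$ and let $x$ be non-real. The modifications with $y=\bar x$ and $\ell'=h_x(\cdot,\ell)$ inherit the pairing and the frames, so they again lie in $M_{\q,o}$. They form a cycle $\Pi_h\simeq\PP(E_{\bar x})$. Following \cite{EFK3}, define the Hecke operator
$$H(x)\psi(E)=\int_{\Pi_h}\alpha_\psi .$$
It is defined when $x$ and $\bar x$ are outside the support of $\cW$. If $\psi$ is real analytic, then $H(x)\psi(E)$ is real analytic in $x$.

Near a real point $s$ we can trivialize $E$ so that $h$ is a constant diagonal matrix with entries $\pm1$. For $s\in O_0$ this gives $\Pi_h=\Pi$. Thus for analytic $\psi$
\begin{equation}\label{HQ}
H(x)\psi=Q(x,\bar x)\psi\qquad\mbox{on both sides of $O_0$,}
\end{equation}
near any point of $O_0$ outside $o$ and the support of $\cW$.

\begin{predl}\label{sa}
The operators $S_l(s)$ with real $s$ are symmetric in $L^2(M_{\q,o},\cL)$. This space and each ${\cal H}(\q,\la)$ have orthonormal bases of joint eigensections. The eigenvalues have finite multiplicities and do not accumulate.
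\end{predl}
{\it Proof.} The stack of bundles of degree zero has only constant regular functions. The complement of the diagonal in $\Si^2$ has only constant invertible regular functions. Hence the same is true for the stack $Y$ of all quadruples $(x,y,E,E')$ with $x\neq y$. So an isomorphism between two line bundles, on $Y$ or on the stack of bundles, is unique up to a constant.

Serre duality lifts the real structure to an antilinear map $\iota$ of $\cL$. By uniqueness, $\iota^{\otimes2}$ is a constant multiple of the real structure of the canonical bundle. So $\langle\psi,\psi'\rangle={\rm const}\int\psi\otimes\iota\psi'$ for an orientation of $M_{\q,o}$. For the same reason $\iota$ is compatible with (\ref{can}) up to a constant.

The bundle $E$ is a modification of $E'$ with $x$ and $y$ interchanged. Thus (\ref{can}) identifies $\cL_E\otimes\cL_{E'}$ with $K_{Y/\Si^2}\otimes(\ka_x\ka_y)^{1-N}$ in two ways, and they differ by a constant. Consequently both $\langle H(x)\psi,\psi'\rangle$ and $\langle\psi,H(\bar x)\psi'\rangle$ are constant multiples of the integral of $\psi(E')\otimes\iota\psi'(E)$ over the compact connected manifold of real pairs $(E,E')$. So $H(x)^*=cH(\bar x)$ in the upper half-plane, with $c$ constant.

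The leading term of (\ref{HQ}) gives $c=1$. It follows that all Taylor coefficients of $Q(x,y)$ at $(s,s)$, $s\in O_0$, are symmetric. The $S_l(s)$ are real polynomials in these commuting coefficients, so they are symmetric. By analytic continuation $S_l(x)^*=S_l(\bar x)$ for all $x$.

Finally, $\sL$ is symmetric and elliptic. Its eigenspaces are finite-dimensional, and they are preserved by the Hamiltonians and by $U(N)^n$. $\Box$

\bigskip
{\bf 2.} On an indefinite oval (\ref{HQ}) no longer holds. It is replaced by the following relation.

\begin{predl}\label{jump}
Let $s$ be a real point outside $o$ and the support of $\cW$, and let $\psi$ be real analytic. Put $x=s+\sqrt{-1}\,t/2$. Then $H(x)\psi(E)$ has Taylor expansions as $t\to+0$ and as $t\to-0$. Their sum is twice the Taylor series of $Q(x,\bar x)\psi(E)$.
\end{predl}
{\it Proof.} In this proof $i=\sqrt{-1}$. Trivialize $E$ near $s$ so that $h$ is constant and diagonal, of signature $(p,q)$. Put $\Phi(R)=(B_R\psi)(E)$, where $B_R=1+R/(z-y)$ and $y=s+\frac12\tr R$. This function is holomorphic in the matrix $R$ near $R=0$.

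The real modifications of the form (\ref{BR}) have $R=\mp iww^\dagger$, where $w\in\C^N$, $w^\dagger=h(\cdot,w)$ and $h(w,w)=\pm t$. They fill $\Pi_h$ except for the isotropic lines. Put
$$F_\pm(t)=\pi^{-N}\int_{\C^N}\Phi(\mp iww^\dagger)\,\delta\big(h(w,w)\mp t\big)\,dw ,$$
where $dw$ is the Lebesgue measure. In homogeneous coordinates, $dP$ restricted to $\Pi_h$ is $\det h\cdot h(w,w)^{-N}$ times a positive form independent of $h$. So (\ref{alpha}) gives, for $t\ne0$,
\begin{equation}\label{G}
H(x)\psi(E)=\sgn(t)\,G(t),\qquad G=i^{N-1}(-1)^q\big(F_++(-1)^NF_-\big).
\end{equation}
The sum of the two expansions of $H$ is thus the jump of the Taylor series of $G$ at $t=0$.

We first show that only a neighbourhood of $R=0$ contributes to the jump. Perform the modification in two steps, first at $y$ and then at $x$. This gives a smooth proper family over all pairs $(x,y)$ near $(s,s)$, including $x=y$. Remove the locus where $x=y$ and $E'=E$. On the rest, the intermediate bundle is $E+E'$, so the real structure acts there. Its real points over ${\rm Re}\,x=s$ form a manifold on which $t$ is a submersion.

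The relative form $\alpha_\psi$ is holomorphic near these points. This is clear for $x\ne y$. It also holds in the chart given by the matrices $R$ of rank one, because $(\tr R)^{N-1}dP$ is the Gelfand--Leray form of the function $\tr R$ on that cone. The remaining set has codimension two.

By (\ref{G}), the orientation of $\Pi_h$ multiplied by $\sgn(t)$ is continuous across $t=0$ in this chart. The chart is dense in the fibre $t=0$, so the orientation is continuous everywhere. Hence the part of $G$ coming from outside a neighbourhood of $R=0$ is smooth in $t$.

We may therefore insert a cut-off function equal to $1$ near $w=0$. The singularity of such integrals is classical \cite{GS}. For smooth $\varphi$ with compact support, stationary phase gives
$$\pi^{-N}\int\varphi(w)e^{i\xi h(w,w)}dw\sim(-1)^q\sum_k\frac{(\Delta^k\varphi)(0)}{k!}(-i\xi)^{-N-k},\qquad\xi\to\pm\infty,$$
where $\Delta=\sum_a\p^2/\p w_a\p w_a^\dagger$. We invert the Fourier transform. Then $F_+$ is smooth up to $t=0$ from each side, and its Taylor series jumps by $(-1)^qT(t)$, where
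$$T(t)=\sum_k\frac{t^{N-1+k}}{k!\,(N-1+k)!}\,\Delta^k\Phi(-iww^\dagger)\Big|_{w=0}.$$
In this formula $w$ and $w^\dagger$ can be treated as independent variables, so $T$ depends only on $\Phi$ and not on $h$. Taking the standard positive form for $h$, we see that $i^{N-1}T(t)$ is the Taylor series of $Q(x,\bar x)\psi(E)$.

Replacing $-i$ by $i$ in the argument of $\Phi$ multiplies the $k$-th term by $(-1)^k$. Replacing also $t$ by $-t$, we find that the jump of $F_-$ is $(-1)^{q+N}T(t)$. So the jump of $G$ is $2i^{N-1}T(t)$. $\Box$

\bigskip
{\bf 3.} Let $\chi$ be an oper whose solutions are meromorphic near every point of $\Om$. Take a column of independent solutions near $I_0$. Let $f_+$ and $f_-$ be its continuations to the upper and lower half-planes. Near any gap $I$ we have
$$f_+=A_If_-$$
with a constant matrix $A_I$. We call the $A_I$ the {\it transition matrices} of $\chi$. They are defined up to a common conjugation.

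\begin{predl}\label{mon}
Let $\cW$ be a tensor product of bundles $V_\mu(E_w)$ with distinct points $w$ in the interior of $\Si_+$. Let $\chi$ be an eigenvalue on invariant sections of $\cL\otimes\cW$. Then the solutions of $\chi$ are meromorphic near every point of $\Om$. Moreover, $A_I=1$ for all gaps over $O_0$, and $(A_I-1)^2=0$ for all gaps.
\end{predl}
{\it Proof.} Let $\psi$ be an eigensection, and choose $E$ with $\psi(E)\ne0$. The oper has no singularities in the lower half-plane, so $f_-$ and $f_-^*$ are defined.

By (\ref{HQ}) and (\ref{ff}), $H(x)\psi(E)=f_-^*(\bar x)f(x)\psi(E)$ just above $I_0$. The left side is real analytic and single-valued on the upper half-plane without the points $w$. The entries of $f_-^*$ are independent, so $f$ continues to a single-valued function $f_+$ there. It is meromorphic at the points $w$ by Lemma \ref{exp}. Continuing also from the lower side of $I_0$, we get
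$$H(x)\psi(E)=f_\mp^*(\bar x)f_\pm(x)\,\psi(E)\qquad\mbox{for }\pm{\rm Im}\,x>0 .$$

Near a gap $I$ these two scalar factors are $f_-^*(\bar x)A_I^{\pm1}f_-(x)$, while $Q_\chi(x,\bar x)=f_-^*(\bar x)f_-(x)$. Over $O_0$, formula (\ref{HQ}) gives $A_I=1$. For any gap, Proposition \ref{jump} gives $A_I+A_I^{-1}=2$. $\Box$

\section{Schottky description of the spectrum}

{\bf 1.} We say that an oper has {\it type} $\la$ if it is holomorphic outside $o$, and near each $o_a$ it has a basis of meromorphic solutions of orders (\ref{expo}) with $\mu=\la_a$. Let $\Spec(\q,\la)$ be the set of joint eigenvalues of the Hamiltonians (\ref{D}) in ${\cal H}(\q,\la)$.

\begin{theor}
For any $N$, $g\ge1$, $\q$ and $\la$, the quantum Hitchin Hamiltonians have an orthonormal eigenbasis in ${\cal H}(\q,\la)$, with discrete spectrum and finite multiplicities. An oper belongs to $\Spec(\q,\la)$ if and only if it has type $\la$ and
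\begin{equation}\label{main}
(A_I-1)^2=0,\qquad\rk(A_I-1)\le\min(p_i,q_i)
\end{equation}
for every gap $I$ over $O_i$, $i=0,\dots,r$.
\end{theor}

\begin{cor}
If $m_i(\q)\le m_i(\q')$ for all $i$, then $\Spec(\q,\la)\subset\Spec(\q',\la)$. In particular, every eigenvalue occurs for the quasi-split forms on $O_1,\dots,O_r$.
\end{cor}

\begin{cor}
Suppose that an oper of type $\la$ has $A_I=1$ over $O_0$, and $(A_I-1)^2=0$ for the other gaps. Then its coefficients are real on the real axis.
\end{cor}

The second corollary follows from the quasi-split case and Proposition \ref{sa}, since a matrix with square zero has rank at most $N/2$. The first sentence of the Theorem is Proposition \ref{sa}. We prove the second in three lemmas.

\bigskip
{\bf 2.} We begin with the local systems allowed by Proposition \ref{mon}. The group $\G$ acts on $f_+$ and $f_-$ by two representations. They coincide exactly when $A_I=1$ for all gaps over $O_0$. Call this representation $\sigma$. Then $A_{\gamma I}=\sigma(\gamma)A_I\sigma(\gamma)^{-1}$. So the local system on $\Si$ is given by the data
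$$\sigma:\G\to GL(N),\qquad A_i=A_{I_i},\qquad(A_i-1)^2=0,\qquad A_i\sigma(c_i)=\sigma(c_i)A_i ,$$
where $i=1,\dots,r$. These data form a closed subvariety of ${\rm Hom}(\pi_1\Si,GL(N))$.

Let $j=(j_1,\dots,j_r)$ with $0\le j_i\le N/2$; such indices are ordered componentwise. Let $\La_j$ be the closure of the locus where $\rk(A_i-1)=j_i$ for all $i$. Centralizers in $GL(N)$ are connected, and $c_1,\dots,c_r$ are part of a free basis. Therefore $\La_j$ is irreducible of dimension $gN^2$. Condition (\ref{main}) says that the monodromy lies in $\La_j$ for some $j\le m(\q)$.

If $A_i-1$ has rank $j_i$, it identifies $\C^N/\ker(A_i-1)$ with a $\sigma(c_i)$-invariant subspace of $\ker(A_i-1)$. So the characteristic polynomial of $\sigma(c_i)$ is divisible by the square of a polynomial of degree $j_i$. This condition is closed. Hence
\begin{equation}\label{simple}
\mbox{on $\La_j$ the matrix $\sigma(c_i)$ has at most $N-2j_i$ simple eigenvalues.}
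\end{equation}

\begin{lem}\label{comp}
For each $\q$ there is a set $\cJ(\q)$ of indices with the following property. For all $o$ and $\la$, the set $\Spec(\q,\la)$ consists exactly of the opers of type $\la$ with monodromy in $\bigcup_{j\in\cJ(\q)}\La_j$.
\end{lem}
{\it Proof.} {\it (a) A family of coefficient bundles.} Let $k>2N(g-1)$, and put
$$\cB=\Sym^k\Si\times\Sym^{Nk}\Si .$$
Push $E^{\boxtimes Nk}$ forward to $\Sym^{Nk}\Si$ and take the invariants of the symmetric group. The result is a vector bundle; denote its fibre at $D$ by $W_D(E)$. For $b=(D_-,D_+)\in\cB$ put
$$\cW_b=W_{D_+}(E)\otimes\bigotimes_{w\in D_-}(\det E_w)^{-1}.$$
This is a holomorphic family of coefficient bundles. If $D_+$ is reduced, then $W_{D_+}(E)=\bigotimes_{w\in D_+}E_w$.

In general, let $D_-=\sum k_ww$ and $D_+=\sum n_ww$. Then $\cW_b$ has a functorial filtration whose quotients are the irreducible summands $\bigotimes_wV_{\mu_w}(E_w)$ of
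$$\bigotimes_wE_w^{\otimes n_w}\otimes(\det E_w)^{-k_w}.$$
Indeed, the gauge transformations equal to $1$ at the points $w$ act unipotently. The action of the constant ones does not change, up to isomorphism, when the points of $D_+$ are moved apart.

The Riesz projectors of $\sL$ are exact on short exact sequences of coefficient bundles. So an oper is an eigenvalue for $\cW_b$ if and only if it is an eigenvalue for one of these quotients. Here and below we consider invariant sections.

Near a point $b_0\in\cB$ we can identify the smooth equivariant bundles $\cW_b$ on $M_{\q,o}$, holomorphically in $b$, by a partition of unity and averaging. We can also use the same points $s_a$ in (\ref{L}). Then $\sL$ is a holomorphic family of elliptic operators. A circle in its resolvent set at $b_0$ defines a holomorphic vector bundle ${\cal M}_b$ of finite rank, the image of the Riesz projector. The $S_l(x)$ act on it by commuting matrices, holomorphic in $b$ and $x$.

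\medskip
{\it (b) Families of opers.} Let ${\cal V}$ be a flat bundle of rank $N$ on $\Si$. A line subsheaf of ${\cal V}$ has degree at most $(N-1)(g-1)$. To see this, take its Wronskian in the smallest flat subbundle containing it. Applying this to ${\cal V}^*$ and using Serre duality, we get $H^1({\cal V}\otimes\ka^{1-N}(D_-))=0$. So the spaces $H^0({\cal V}\otimes\ka^{1-N}(D_-))$ form a holomorphic vector bundle of rank $Nk-N^2(g-1)$ over $\La_j\times\Sym^k\Si$.

Let $Z_j$ be the open part of its total space where the Wronskian of the section $f$ is not identically zero. This is an irreducible analytic space of dimension $N^2+\dim\cB$, and $GL(N)$ acts freely on it. The Wronskian is a section of $\det{\cal V}\,(ND_-)$; let $D_+$ be its divisor. A point $\zeta\in Z_j$ thus gives a point $b(\zeta)=(D_-,D_+)\in\cB$ and the oper $\chi_\zeta$ that annihilates $f$. Both are invariant under $GL(N)$.

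Let $Z_j'\subset Z_j$ be the set where $\chi_\zeta$ is an eigenvalue for $\cW_{b(\zeta)}$. Locally this means that the matrices $S_l(x)-\chi_{\zeta,l}(x)$ have a common null vector in ${\cal M}_{b(\zeta)}$, where the circle surrounds the value of $\chi_\zeta$ on $\sL$. So $Z_j'$ is a closed invariant analytic subset. Put
$$\cJ_k=\{j:\ Z_j'=Z_j\}.$$
If $j\notin\cJ_k$, then $\dim Z_j'<N^2+\dim\cB$, so $b(Z_j')$ has measure zero in $\cB$.

We claim that $\cJ_{k+1}\subset\cJ_k$. Take a point $\zeta$ for the value $k$, and a point $w$ outside $D_\pm$. The same $f$ defines a point for the value $k+1$, lying over $(D_-+w,D_++Nw)$. If $j\in\cJ_{k+1}$, then $\chi_\zeta$ is an eigenvalue for $\cW_{b(\zeta)}\otimes V_\mu(E_w)$ with some $\mu$. Since $\chi_\zeta$ is holomorphic at $w$, Lemma \ref{exp} gives $\mu=0$. This proves the claim. So the finite sets $\cJ_k$ stabilize, and we let $\cJ(\q)$ be their stable value.

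\medskip
{\it (c) Sufficiency.} Let $\chi$ have type $\la$ and monodromy in $\La_j$, with $j\in\cJ(\q)$. Choose large integers $k_a$. The solutions of $\chi$ define a point of $Z_j$ over
\begin{equation}\label{b0}
b_0=\Big(\sum_ak_ao_a,\ \sum_a(|\la_a|+Nk_a)o_a\Big),
\end{equation}
where $|\la_a|$ is the sum of the entries of $\la_a$. So $\chi$ is an eigenvalue for $\cW_{b_0}$, and hence for some $\bigotimes_aV_{\mu_a}(E_{o_a})$. By Lemma \ref{exp}, $\mu_a=\la_a$.

\medskip
{\it (d) Necessity.} Let $\chi\in\Spec(\q,\la)$. Scalar automorphisms of $E$ act trivially on $\cL$, so $\sum|\la_a|=0$. For large $k_a$, the bundle $\bigotimes_aV_{\la_a}(E_{o_a})$ is one of the quotients in the filtration of $\cW_{b_0}$, with $b_0$ given by (\ref{b0}). So $\chi$ is an eigenvalue for $\cW_{b_0}$.

Choose $b_\nu\to b_0$ consisting of distinct interior points of $\Si_+$, and lying outside the null sets $b(Z_j')$, $j\notin\cJ(\q)$. There are eigenvalues $\chi_\nu$ for $\cW_{b_\nu}$ that converge to $\chi$ locally uniformly outside $o$. Indeed, take a linear combination of Hamiltonians that separates the joint eigenvalues in ${\cal M}_{b_0}$. Its Riesz projector splits off a nonzero subbundle of ${\cal M}$ whose only joint eigenvalue at $b_0$ is $\chi$. Take $\chi_\nu$ in this subbundle.

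By Proposition \ref{mon} and Lemma \ref{exp}, $\chi_\nu$ comes from a point of some $Z_j'$ over $b_\nu$. By the choice of $b_\nu$ we have $j\in\cJ(\q)$. In the limit, $\chi$ has trivial monodromy around each $o_a$, and its monodromy on $\Si$ lies in the closed set $\bigcup_{j\in\cJ(\q)}\La_j$. By Lemma \ref{exp} it has type $\la$. $\Box$

\bigskip
{\bf 3.} It remains to find $\cJ(\q)$. Fix $o$. Let $\chi_\nu$ be opers with regular singularities at $o$ and no others, and let $t_\nu\to+\infty$. We say that $(a_1,\dots,a_N)$ is their {\it classical limit} if $t_\nu^{-l}\chi_{\nu,l}\to a_l$ locally uniformly outside $o$. The next statement is a standard fact about commuting operators; compare \cite{CdV}.

\begin{lem}\label{cl}
The classical limits of sequences in $\bigcup_\la\Spec(\q,\la)$ are exactly the tuples $(e_1(\phi),\dots,e_N(\phi))$, where $\phi$ is a real Higgs field on $M_{\q,o}$.
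\end{lem}
{\it Proof.} The opers in question form a finite-dimensional affine space. If two of them have the same $\chi_1,\dots,\chi_{l-1}$, then their coefficients $\chi_l$ differ by an $l$-differential with poles of order at most $l$ at $o$. Such a differential is determined by its values at the points $s_a$ of (\ref{L}). So $\chi_l$ is an affine function of the numbers $\chi_{l'}(s_a)$ with $l'\le l$, and a limit of $t_\nu^{-l}\chi_{\nu,l}$ is such a differential. It is therefore enough to consider the values at the points $s_a$.

For real numbers $a_{l,a}$ consider the operator
$$\sum_{l,a}\big(t^{-l}S_l(s_a)-a_{l,a}\big)^{2N!/l}$$
in $L^2(M_{\q,o},\cL)$. It is a self-adjoint semiclassical operator with Planck constant $1/t$, and its symbol is $\sum(e_l(\phi(s_a))-a_{l,a})^{2N!/l}$. It is elliptic, because a nilpotent Hermitian matrix is zero. By the G\aa rding inequality and the use of coherent states \cite{Z}, its lowest eigenvalue tends to the minimum of the symbol as $t\to\infty$. By Proposition \ref{sa}, its eigenvalues are its values on $\bigcup_\la\Spec(\q,\la)$. Both inclusions follow. $\Box$

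\begin{lem}
$\cJ(\q)=\{j:\ j\le m(\q)\}$.
\end{lem}
{\it Proof.} {\it (a) A real Higgs field.} Let $j\le m(\q)$. Take the Hermitian bundle with trivial $\rho$ from the proof of Proposition 2.1. Near $O_i$ it is trivial, with constant $h$. Choose a real projective coordinate $e^\theta$ on $I_i$ in which $c_i$ is a dilation.

Choose a constant $h$-self-adjoint matrix $X_i$ with $j_i$ pairs of non-real conjugate eigenvalues and $N-2j_i$ real eigenvalues. This is possible because $j_i\le\min(p_i,q_i)$. We take the real parts of the eigenvalues to be different, except within each pair.

The complement of $O_1\cup\dots\cup O_r$ in $\Si$ is connected. By the Runge theorem, the forms $X_id\theta$ can be approximated uniformly on these ovals by a meromorphic section of $\End E\otimes K$ with a single pole on $O_0$. We can split this pole into nearby simple real poles, since $H^1(\End E\otimes K(D))=0$ for every nonzero effective divisor $D$. Let $o$ be the set of these poles. Averaging with the real structure, we obtain a real Higgs field $\phi$ on $M_{\q,o}$ which is as close as we wish to $X_id\theta$ on each $O_i$.

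By Lemma \ref{cl} there are $\chi_\nu\in\Spec(\q,\la^{(\nu)})$ with classical limit $(e_l(\phi))$. By Lemma \ref{comp} we may assume that their monodromies all lie in one $\La_{j'}$, with $j'\in\cJ(\q)$.

\medskip
{\it (b) We have $j'\le j$.} Write the equation $\chi_\nu f=0$ on $O_i$ in the coordinate $\theta$, as a periodic system for the vector $(t_\nu^{-l}\p_\theta^lf)_{l<N}$. After a constant change of basis it takes the form
$$\p_\theta Y=t_\nu\big(-X_i^{\rm diag}+R_\nu(\theta)\big)Y,$$
where $X_i^{\rm diag}$ is the diagonal form of $X_i$. If the approximation in (a) is good enough and $\nu$ is large, then $\|R_\nu\|<\varepsilon$, with $\varepsilon$ as small as we wish.

Let $c$ be a real number at distance more than $\varepsilon$ from the real parts of all eigenvalues of $-X_i$. Expanding in Fourier series, we see that no Floquet exponent has real part $t_\nu c$. This stays true while $R_\nu$ is scaled to zero. So the number of exponents on each side of this line is the same as for $R_\nu=0$.

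Hence each real eigenvalue of $X_i$ gives an eigenvalue of $\sigma(c_i)$ whose modulus differs from those of all the others. Thus $\sigma(c_i)$ has at least $N-2j_i$ simple eigenvalues. By (\ref{simple}), $j_i'\le j_i$.

\medskip
{\it (c) If $j'\in\cJ(\q')$ for some signature $\q'$, then $j\le m(\q')$.} By Lemma \ref{comp}, the $\chi_\nu$ are then eigenvalues for $\q'$ too. By Lemma \ref{cl}, $\phi$ has the same characteristic polynomial as a real Higgs field $\phi'$ on $M_{\q',o}$. At a point of $O_i$, the operator $\phi'$ is self-adjoint and has $j_i$ eigenvalues in the upper half-plane. The corresponding eigenvectors span an isotropic subspace. So $j_i\le m_i(\q')$.

\medskip
{\it (d) Conclusion.} We prove by induction on $\sum j_i$ that $j\in\cJ(\q)$ for every $\q$ with $j\le m(\q)$. Construct $j'\le j$ as above, and suppose that $j'\ne j$. Take $\q'=j'$, so that $m(\q')=j'$. By the induction hypothesis $j'\in\cJ(\q')$. Then (c) gives $j\le j'$, a contradiction. So $j=j'\in\cJ(\q)$.

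Conversely, let $j\in\cJ(\q')$ for some $\q'$. Apply the construction with $\q=j$. We have just seen that it gives $j'=j$. So $j\le m(\q')$ by (c). $\Box$

\bigskip
This lemma and Lemma \ref{comp} together prove the Theorem.

\bigskip
{\bf 4.} As an example, let $\G$ be generated by a real dilation. Then $\Om=\C^*$ and $\Si$ is an elliptic curve. The gaps are the positive and negative half-axes, and we put the form $U(p,q)$ on the negative one. For $\la=0$ the opers are
$$\chi=z^{-N}\prod_{a=1}^N(z\p_z-\nu_a),$$
and the transition matrix is the monodromy around $z=0$.

Condition (\ref{main}) says that the $\nu_a$ are integers, that no value is taken three times, and that at most $\min(p,q)$ values are taken twice. Equivalently, the $\nu_a$ can be divided into $p$ distinct integers and $q$ distinct integers. Such pairs of sets label the irreducible characters of $U(p)\times U(q)$. This agrees with Proposition 2.1, by which the Hermitian bundles in this case are the conjugacy classes of $U(p)\times U(q)$.

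With one marked point and $\la\ne0$, the classical system is the elliptic spin Calogero system of \cite[Section 5]{LO}. The Theorem then gives its quantum spectrum on each of these real forms.

\end{document}
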